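# Carleman weights are necessary: the sharp geometric condition for controlling waves with time-dependent potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the regions from which the wave equation is observable, or exactly controllable, for all time-dependent lower order terms. The geometric control condition is known not to suffice. We prove that the right condition is the hypothesis of the Carleman method. If a compact set carries no Carleman weight, then every neighbourhood of it contains the support of a nonzero wave with a smooth real potential. For cylinders and large times, this holds on every compact Riemannian manifold with boundary. For arbitrary space-time regions and a prescribed time, it holds when the unobserved boundary is convex or empty. One consequence is that the optimal time for control from outside a convex body is twice its circumradius, rather than its diameter.

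## 1. Introduction

Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\ge2$, with or without boundary, and let $\nu$ be the outward normal. Put
$$Q=[0,T]\times M,\qquad \Sigma=\mathbb R\times\partial M,\qquad \Box=-\partial_t^2+\Delta_g .$$
Functions are real unless stated otherwise, and "open" means relatively open. Consider
$$\Box u+Xu+Vu=0,\qquad u|_\Sigma=0, \tag{1}$$
where $X$ is a smooth vector field on $Q$ and $V\in L^\infty(Q)$. Call an open set $W\subset Q$ **universal** if, for all $X$ and $V$, the weak solutions of (1) satisfy
$$\|(u,u_t)|_{t=0}\|_{L^2\times H^{-1}}\le C\|u\|_{L^2(W)}, \tag{2}$$
with $C$ depending on $V$ only through $\|V\|_\infty$. By duality [15], (2) is equivalent to exact controllability of the adjoint equation in $H^1_0\times L^2$ with controls in $L^2(W)$. Our aim is to identify the universal sets.

### Previous results

For time-independent coefficients, the essentially sharp condition for (2) is the geometric control condition (GCC), which asks that every ray meet $W$ [3, 4, 13]. The unique continuation step in that theory extends to coefficients analytic in time [21].

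For general coefficients, the known sufficient conditions come from Carleman estimates and require a convex weight [6, 7, 12, 22]. Shao [20] and Jena [11] shrank the classical regions to the exterior of a null cone. Conditions of multiplier type are more restrictive than GCC [17].

In the negative direction, Alinhac [1], Alinhac–Baouendi [2] and Guisset–Shao [9] constructed counterexamples to unique continuation near a hypersurface, with complex potentials. The strongest result to date is due to Liao, Lü and Zhang [14]. On specially constructed domains they found a set satisfying GCC and a smooth real time-periodic potential for which (2) fails. They pose as an open problem the general characterization of the sets that ensure observability for arbitrary bounded time-dependent potentials.

### New results

A compact set $E\subset M$ satisfies **condition (C)** if there is $f\in C^\infty(M)$ with
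$$\nabla^2f>0\ \text{ on }E,\qquad \partial_\nu f<0\ \text{ on }E\cap\partial M .$$

**Theorem 1 (cylinders).**

1. If $\omega\subset M$ is open and $M\setminus\omega$ satisfies (C), then $[0,T]\times\omega$ is universal for large $T$.
2. If a compact set $E$ does not satisfy (C), then for every neighbourhood $U$ of $E$ there are $u,V\in C^\infty([0,\infty)\times M)$ with
$$\Box u+Vu=0,\qquad u|_\Sigma=0,\qquad u\not\equiv0,\qquad \operatorname{supp}u\subset[0,\infty)\times U .$$

Condition (C) passes from $E$ to a neighbourhood of $E$. Hence *$\omega$ contains the closure of an open set that is universal in some finite time if and only if $M\setminus\omega$ satisfies (C).* This solves the problem of [14], up to the distinction between a set and its closure that is also present for GCC.

Next we fix $T$ and allow any region. A smooth function $\phi$ is **light-convex at $p$** if $\nabla^2\phi(\ell,\ell)>0$ for every null vector $\ell\neq0$ at $p$ and, in case $p\in\Sigma$, also $\partial_\nu\phi(p)<0$. A **Carleman weight** for a compact set $F\subset Q$ is a function $\phi\in C^\infty(Q)$ that is

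- light-convex at every point of $F$,
- positive on $F\cap\{t=T/2\}$, and
- negative on $F\cap\{t=0\text{ or }T\}$.

Embed $M$ in a closed Riemannian manifold of the same dimension, with distance $d$. We say that $M$ is **convex near $F$** if, for some $r>0$, the minimizing geodesic from $y$ to $x$ lies in $M$ whenever $(s,y)\in F$, $x\in M$ and $d(x,y)<r$. This holds for convex Euclidean domains, for closed manifolds, and whenever $F$ misses $\Sigma$.

**Theorem 2 (arbitrary regions, prescribed time).**

1. If $W\subset Q$ is open and $Q\setminus W$ has a Carleman weight, then $W$ is universal.
2. Let $F\subset Q$ be a compact set with no Carleman weight, and let $M$ be convex near $F$. Then for every neighbourhood $U$ of $F$ there are $u,V\in C^\infty(Q)$ with
$$\Box u+Vu=0,\qquad u|_\Sigma=0,\qquad u\not\equiv0,\qquad \operatorname{supp}u\subset U .$$

Under the convexity assumption, then, *$W$ contains the closure of a universal set if and only if $Q\setminus W$ has a Carleman weight.* Apart from borderline cases, no method can give smaller regions or shorter times than the Carleman method. Beyond its reach even approximate controllability fails, already for a smooth real potential.

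**Corollary 3.**

(a) Let $M\subset\mathbb R^n$, and let $E$ be a convex body of circumradius $R$ in the interior of $M$. Then $[0,T]\times(M\setminus E)$ is universal if $T>2R$, and is not universal if $T<2R$.

(b) Let $M$ be the unit ball and let $\Gamma\subset\partial M$ be closed. Every neighbourhood of $\Gamma$ is universal in some finite time if and only if $\Gamma$ contains a closed hemisphere.

(c) On any $M$, a finite union of smooth domains with strictly convex boundaries and disjoint closures in the interior of $M$ is not universal in any time.

In (a), GCC holds as soon as $T>\operatorname{diam}E$, while $2R=\sqrt{2n/(n+1)}\,\operatorname{diam}E$ for a regular simplex. Part (a) also shows that the time in [11] is optimal for thin boundary collars of a convex domain, when the weight is centred at the circumcentre.

The new content of each theorem is part 2. Part 1 is the classical method, which we include in the generality needed here (§2). We do not know whether the convexity assumption in Theorem 2 can be removed. The potential in Theorem 1 is not claimed to stay bounded as $t\to\infty$.

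The proof of necessity has three stages. By duality, a set with no weight contains a "concave" closed set, which may be very irregular (§3). We thicken it to an open set whose closure can be recovered from it by repeatedly joining points with light rays (§4). Such an open set carries a wave, built from a random sum of Gaussian beams (§5).

**Notation.** On $\mathbb R\times M$, the symbols $\nabla$ and $\langle\cdot,\cdot\rangle$ refer to $\mathbf g=-dt^2+g$. Norms and distances refer to $dt^2+g$. Null vectors are nonzero. Fix a smooth function $\psi(x)$ with $\psi\le0$ on $M$, and with $\psi=0$, $\partial_\nu\psi=1$ on $\partial M$.

## 2. A weight gives observability

We prove Theorem 2(1). Theorem 1(1) follows by taking $\phi=f-\min f+1-\epsilon(t-T/2)^2$, with $\epsilon$ small and then $T$ large.

Let $P=\Box+X$, and let $\phi$ be a weight for $F=Q\setminus W$. Choose a compact neighbourhood $F'$ of $F$ and a small $\eta>0$ such that, on $F'$, the function $\phi$ is light-convex, is at least $\eta$ for $|t-T/2|\le\eta$, and is negative for $t\notin(\eta,T-\eta)$. Let $\chi$ be a cutoff supported in $F'\cap\{0<t<T\}$ and equal to $1$ near $F\cap\{\eta\le t\le T-\eta\}$. Unmarked norms are in $L^2(Q)$.

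**Step 1: the Carleman estimate.** Let $N$ be any neighbourhood of the critical set of $\phi$, and put $\Psi=e^{s\phi}$. For $s$ large and then $\tau$ large,
$$\tau\int e^{2\tau\Psi}(|dz|^2+\tau^2z^2)\le C\int e^{2\tau\Psi}|Pz|^2+C\tau^3\int_Ne^{2\tau\Psi}z^2 \tag{3}$$
whenever $z\in H^1$ is supported in $F'\cap\{0<t<T\}$, $z|_\Sigma=0$ and $Pz\in L^2$.

To prove this, mollify in $t$ to reduce to $z\in H^2$. Finsler's lemma and a partition of unity give a smooth $\mu_0$ with $\nabla^2\phi-\mu_0\mathbf g>0$ near $F'$. Put $\mu=s\Psi\mu_0$ and $v=e^{\tau\Psi}z$. Then $e^{\tau\Psi}\Box z=Sv+Av-2\tau\mu v$, where
$$Sv=\Box v+\tau^2\langle\nabla\Psi,\nabla\Psi\rangle v,\qquad Av=-2\tau\langle\nabla\Psi,\nabla v\rangle-\tau(\Box\Psi-2\mu)v .$$
Integration by parts gives
$$\begin{aligned}\int Sv\,Av={}&2\tau\int(\nabla^2\Psi-\mu\mathbf g)(\nabla v,\nabla v)+2\tau^3\int(\nabla^2\Psi+\mu\mathbf g)(\nabla\Psi,\nabla\Psi)\,v^2\\&-\tau\int_\Sigma\partial_\nu\Psi\,(\partial_\nu v)^2+O(\tau)\|v\|^2 .\end{aligned}$$
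The first quadratic form is positive definite, and the boundary contribution is nonnegative. With $q=\langle\nabla\phi,\nabla\phi\rangle$,
$$(s\Psi)^{-3}(\nabla^2\Psi+\mu\mathbf g)(\nabla\Psi,\nabla\Psi)\ge c|d\phi|^2+2\mu_0q+sq^2\ge c|d\phi|^2-\mu_0^2/s .$$
For large $s$ this has a positive lower bound outside $N$. Now use $2\int Sv\,Av\le\|Sv+Av\|^2$ and absorb the lower order terms to obtain (3).

**Step 2: an estimate with a remainder.** There is a compact set $W_1\subset W\cap\{0<t<T\}$ such that every finite energy $z$ with $z|_\Sigma=0$ satisfies
$$\sup_t\|(z,z_t)\|_{H^1\times L^2}\le C\big(\|z_t\|_{L^2(W_1)}+\|Pz\|+\|z\|\big). \tag{4}$$
Indeed, let $W_0\subset W$ be the closure of $\{\chi\ne1,\ \eta\le t\le T-\eta\}$. Applying (3) to $\chi z$ gives
$$e^{2\tau e^{s\eta}}\int_{|t-T/2|\le\eta}|dz|^2\le Ce^{2\tau}\|z\|_{H^1(Q)}^2+C_\tau\big(\|z\|^2_{H^1(W_0)}+\|Pz\|^2+\|z\|^2\big).$$
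By the energy inequality, the first term on the right is absorbed for a fixed large $\tau$. Next take a cutoff $\kappa$ equal to $1$ on $W_0$, with support $W_1\subset W\cap\{0<t<T\}$. Integrating $\kappa^2z\,Pz$ by parts bounds $\|z\|_{H^1(W_0)}$ by the right side of (4).

**Step 3: uniqueness.** A finite energy solution $u$ of (1) that vanishes on $W$ is zero.

Otherwise $Y=\operatorname{supp}u\subset F$ meets $\{t=T/2\}$, so $\max_Y\phi>0$. We first perturb the weight so that no maximum point of $\phi|_Y$ is critical. After subtracting a small function, the maximum is attained at a single point $p$, which is nondegenerate if it is critical. If it is critical, then $p\notin\Sigma$. By light-convexity $p$ is not a local maximum of $\phi$ in $Q$, so there are points outside $Y$ arbitrarily near $p$. Composing $\phi$ with a diffeomorphism near the identity moves the critical point to one of them, while the maximum points stay near $p$.

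For this weight, choose $N$ with closure disjoint from the maximum points, and apply (3) to $\chi u$. The potential is absorbed, and $[P,\chi]u$ is supported in $\{\phi\le0\}$. So the right side is $O(e^{2\tau c})$ with $c<\max_Y\Psi$. Letting $\tau\to\infty$ shows that $u$ vanishes near the maximum points, a contradiction.

**Step 4: weak solutions.** Let $Pu=h\in L^2$, with Dirichlet conditions and data $(u_0,u_1)\in L^2\times H^{-1}$. Put $z=z_0+\int_0^tu$, where $z_0\in H^1_0$ solves $(\Delta-1)z_0=u_1$. With $\dot X=[\partial_t,X]$,
$$Pz=f:=z_0+(Xz)|_{t=0}+\int_0^t(h+\dot Xz).$$
By the energy inequality, Gronwall's lemma and density, $z$ has finite energy and $f\in H^1(0,T;L^2)$. Their norms are controlled by the data and by $\|h\|$.

Suppose that $u=0$ on $W$. Extend the problem slightly beyond $T$ and apply (4) to the difference quotients of $z$ in $t$. The right side stays bounded, so $u=z_t$ has finite energy. Taking $h=-Vu$, we see that Step 3 holds for weak solutions.

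Now let $h=0$, and write $z=z'+z''$, where $Pz''=f$ with zero data. Differentiating this equation in $t$ shows that $z''_t\in H^1(Q)$, with norm controlled by the data. Applying (4) to $z'$ gives
$$\|(u_0,u_1)\|_{L^2\times H^{-1}}\le C\big(\|u\|_{L^2(W)}+\|z''_t\|+\|z'\|\big), \tag{5}$$
where $z''_t$ and $z'$, as elements of $L^2(Q)$, depend compactly on the data.

Finally, suppose that (2) fails. Then there are uniformly bounded potentials $V_j$ and solutions $u_j$ with unit data such that $u_j\to0$ in $L^2(W)$. Write $u_j=u_j'+u_j''$, where $Pu_j'=0$ with the same data. The $u_j''$ are bounded in $H^1(Q)$, so a subsequence converges in $L^2$. By (5), applied to differences of the $u_j'$, the data converge along a further subsequence. Thus $u_j\to u$ in $L^2$, and $u$ solves (1) for a weak-$*$ limit $V$ of the $V_j$. It has unit data and vanishes on $W$, which contradicts uniqueness. ∎

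## 3. Without a weight there is a concave set

A closed set $K\subset\mathbb R\times M$ is **concave at $p\in K$** if no function that is light-convex at $p$ has a local maximum on $K$ at $p$.

We use this property in the following form. Let $\varphi$ have a local minimum on $K$ at $p$, with $\partial_\nu\varphi(p)>0$ if $p\in\Sigma$. Then
$$\text{some null }\ell\text{ at }p\text{ satisfies}\quad d\varphi(\ell)=0,\quad \nabla^2\varphi(\ell,\ell)\ge0. \tag{6}$$
Otherwise $e^{-s\varphi}$ would be light-convex at $p$ for large $s$.

**Lemma 4.**

(a) If $F$ has no Carleman weight, it contains a compact set $K$ that meets $\{t=T/2\}$ and is concave at each of its points with $0<t<T$.

(b) If $E$ fails (C), it contains a nonempty compact set $K_0$ such that $\mathbb R\times K_0$ is concave at every point.

The proofs adapt Rossi's local maximum principle [19] and the duality of Harvey–Lawson [10].

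*Proof.* (a) Let $\mathcal C$ be the cone of smooth functions that are light-convex on $F$ and negative on $F\cap\{t=0\text{ or }T\}$. It contains $C_1t^2-\psi-C_2$ for suitable constants. It is stable under regularized maxima with small regularization parameter. By these we mean the usual smooth convex majorants of $\max(a,b)$ that have nonnegative partial derivatives summing to $1$ and equal $\max(a,b)$ away from the diagonal. Put
$$K=\{p\in F:\ \phi(p)\le0\text{ for all }\phi\in\mathcal C\}.$$
If $K$ missed $\{t=T/2\}$, a regularized maximum of finitely many members of $\mathcal C$ would be a Carleman weight.

Suppose that $\varphi$ is light-convex at $p\in K$, where $0<t(p)<T$, and has a local maximum on $K$ there. Make the maximum strict and add a constant. We obtain a small closed ball $D$ about $p$ on which $\varphi$ is light-convex, with $\varphi(p)>0$ and $\varphi<0$ on $K\cap\partial D$.

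At each point of $F\cap\partial D$, some member of $\mathcal C$ exceeds $\varphi$. At points of $K$, use a small multiple of any member. At other points, use a large multiple of a member that is positive there. By compactness, a single $\phi\in\mathcal C$ exceeds $\varphi$ on $F\cap\partial D$.

Inside $D$, replace $\phi$ by its regularized maximum with $\varphi$. The result is smooth near $F$, so it agrees near $F$ with a member of $\mathcal C$. It is positive at $p$, contradicting $p\in K$.

(b) Consider the pairs $(\nabla^2f(e,e),-\partial_\nu f)$ as continuous functions on the disjoint union of the unit tangent bundle over $E$ and the set $E\cap\partial M$. They form a linear space containing no strictly positive function. By Hahn–Banach, a nonzero positive measure annihilates this space. Let $K_0$ be the projection of its support to $M$.

Suppose that $\varphi$ is light-convex at $(s,y)\in\mathbb R\times K_0$ and has a local maximum on this set there. Then $\varphi_{tt}\le0$. Averaging over $\ell=(\pm1,e)$ shows that $f=\varphi(s,\cdot)$ satisfies the inequalities in (C) at $y$. As above, we may assume that they hold on a ball $D$, with $f(y)>0$ and $f<0$ on $K_0\cap\partial D$.

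Let $\chi$ be smooth and convex, vanishing on $(-\infty,0]$, with $\chi'>0$ on $(0,\infty)$. Then $\chi(f)1_D$ is smooth near $K_0$. The pair it defines is nonnegative on the support of the measure and positive over a neighbourhood of $y$. So the measure does not annihilate it, a contradiction. ∎

## 4. Thickening a concave set

A **segment** is a curve $t\mapsto(t,x(t))$ on a compact interval, where $x$ is a unit speed geodesic in $M$ with both ends in the interior. It may meet $\partial M$ at most once, transversally, and is then reflected.

For open sets $O,N\subset\mathbb R\times M$, put $O_0=O\cap N$. Obtain $O_{j+1}$ by adding to $O_j$ all segments in $N$ with both ends in $O_j$. A point near a segment lies on a nearby segment, so each $O_j$ is open. Put $\operatorname{hull}_N(O)=\bigcup_jO_j$. This is an analogue of the lamination convex hull of the calculus of variations.

Given a closed interval $I$, we call $O$ **self-supporting over $I$** if every $q\in\overline O$ with $t(q)\in I$ lies in $\operatorname{hull}_N(O)$ for every open $N\ni q$. In §5 we prove the following.

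**Proposition 5.** Let $O$ be self-supporting over $I$ and meet $\operatorname{int}I\times M$. Let $U$ be a neighbourhood of $\overline O\cap(I\times M)$. Then there are $u,V\in C^\infty(I\times M)$ with $\Box u+Vu=0$, $u|_\Sigma=0$, $u\not\equiv0$ and $\operatorname{supp}u\subset U$.

In this section we find self-supporting sets near the sets of Lemma 4.

### 4.1. A coupling lemma

Write $q=(t,x)$ and $p=(s,y)$. Consider two conditions on a smooth function $\Phi(q,p)$ at a point.

**(P1)** $\partial_{\nu_x}\Phi>0$ if $q\in\Sigma$, and $\partial_{\nu_y}\Phi>0$ if $p\in\Sigma$.

**(P2)** Whenever $\ell$ is null at $p$ and $d_p\Phi(\ell)=0$, the covector $d_q\Phi$ is spacelike, and there is a null $\ell'$ at $q$ with
$$d_q\Phi(\ell')=0,\qquad \nabla^2\Phi\big((\ell',\ell),(\ell',\ell)\big)<0 .$$

The kernel of a spacelike covector meets the null cone transversally, so its null vectors persist when the covector is perturbed. Together with compactness of the set of null directions, this shows that (P2) is an open condition on the point and the 2-jet of $\Phi$.

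**Lemma 6.** Let $K$ be closed, and let
$$O=\{q:\Phi(q,p)<c\text{ for some }p\in K\}$$
be open. Suppose that $\Phi(q_0,p_0)=c$ with $p_0\in K$, that $K$ is concave at its points near $p_0$, and that $\Phi$ is smooth near $(q_0,p_0)$ and satisfies (P1) and (P2) there. Then $q_0\in\operatorname{hull}_N(O)$ for every open $N\ni q_0$.

*Proof.* Suppose that $q_0\in G:=N\setminus\operatorname{hull}_N(O)$. Then $\Phi$ attains its minimum on $G\times K$ at $(q_0,p_0)$. By (6) and (P2), the covector $d_q\Phi=\zeta\,dt+\xi$ is spacelike, that is, $|\zeta|<|\xi|$.

*Case $q_0\in\Sigma$.* Write $\xi=\xi'+\xi_\nu\nu$, with $\xi'$ tangential and $\xi_\nu>0$. Take the ray reflected at $q_0$ with tangential velocity $v=-\zeta\xi'/|\xi|^2$. Along it, at time $t(q_0)+r$,
$$\Phi(\cdot,p_0)-c=r(\zeta+\xi'\cdot v)-|r|\,\xi_\nu\sqrt{1-|v|^2}+O(r^2).$$
We have
$$|\zeta+\xi'\cdot v|=\frac{|\zeta|\xi_\nu^2}{|\xi|^2}<\frac{\xi_\nu^2}{|\xi|}\le\xi_\nu\sqrt{1-|v|^2}.$$
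So a short segment through $q_0$ has both ends in $O$, a contradiction.

*Case $q_0\notin\Sigma$.* Apply the theorem on sums [5, Theorem 3.2] to the zero functions on the locally compact sets $G$ and $K$. For any $\epsilon>0$, it provides points $q_i\to q_0$ in $G$ and $p_i\to p_0$ in $K$, and smooth functions $\varphi_i,\tilde\varphi_i$, such that:

- $\varphi_i|_G$ has a local minimum at $q_i$, and $\tilde\varphi_i|_K$ has one at $p_i$;
- their differentials at these points tend to $d_q\Phi$ and $d_p\Phi$;
- their Hessians at these points tend to forms $A,\tilde A$ with $A\oplus\tilde A\le\nabla^2\Phi+\epsilon\,\mathrm{Id}$.

Coordinate Hessians may be replaced by covariant ones here, because the differentials converge.

By (6), (P1) and compactness, there is a null $\ell$ with $|\ell|=1$, $d_p\Phi(\ell)=0$ and $\tilde A(\ell,\ell)\ge0$. By compactness of the set of such $\ell$, the vectors $\ell'$ in (P2) can be chosen bounded, with the Hessian uniformly negative. So for small $\epsilon$ we get $A(\ell',\ell')<0$.

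For large $i$ there is then a null $\ell_i'$ at $q_i$ with $d\varphi_i(\ell'_i)=0$ and $\nabla^2\varphi_i(\ell_i',\ell_i')<0$. At both ends of a short segment through $q_i$ in this direction, $\varphi_i<\varphi_i(q_i)$. These ends are therefore not in $G$, so they lie in the hull. Hence $q_i$ lies in the hull, a contradiction. ∎

We also need the derivatives of $\rho=d(x,y)$ for nearby points. Identify $T_xM$ with $T_yM$ by parallel transport and put $Z=\exp_y^{-1}x$. If $x$ and $y$ move along geodesics with velocities $e'$ and $e$, then
$$(\rho^2)^{\cdot}=2Z\cdot(e'-e),\qquad(\rho^2)^{\cdot\cdot}\le2|e'-e|^2+C\big(|Z\wedge e|^2+|Z\wedge e'|^2\big). \tag{7}$$
These follow from the first and second variation formulas for the energy of the connecting geodesic, with variation field $(1-r)e+re'$, $0\le r\le1$.

### 4.2. Proof of Theorem 1(2)

Take $K=\mathbb R\times K_0$ from Lemma 4(b), and set
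$$\Phi=\log\rho+\Lambda t+\Lambda_0\big(\psi(x)+\psi(y)\big).$$
The boundary term is borrowed from the theory of reflected diffusions [16]. Choose $\Lambda_0$ large, then $\Lambda$ large, and then the level $c$ very negative. On $\{\Phi\le c,\ t\ge0\}$, the distance $\rho$ is as small as we wish.

If $x\in\partial M$ and $y\in M$, Taylor expansion of $\psi(y)\le0$ about $x$ gives $\partial_{\nu_x}\log\rho\ge-C$. The same holds with $x$ and $y$ exchanged. So (P1) holds for large $\Lambda_0$.

The covector $d_q\Phi$ is spacelike because $1/\rho\gg\Lambda$. Given $\ell=(1,e)$ with $d_p\Phi(\ell)=0$, put $e'=e-\kappa Z$ and $\ell'=(|e'|,e')$. By (7), along $(\ell',\ell)$,
$$\dot\Phi=-\kappa+\Lambda|e'|+\Lambda_0\big(d\psi_x(e')+d\psi_y(e)\big).$$
By the intermediate value theorem, this vanishes for some $\kappa\in[\Lambda/2,2\Lambda]$. For that $\kappa$ we have $d_q\Phi(\ell')=0$, and (7) gives
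$$\ddot\Phi\le-\kappa^2+C(1+\Lambda_0)<0 .$$
This proves (P2).

Define $O$ as in Lemma 6. It is open and contains $K$. Let $q_0\in\overline O\setminus O$ with $t(q_0)\ge0$. Since $e^\Phi$ is continuous and independent of $s$, and $K_0$ is compact, there is $p_0\in K$ with $\Phi(q_0,p_0)=c$. By Lemma 6, $O$ is self-supporting over $[0,\infty)$. Proposition 5 completes the proof. ∎

### 4.3. Proof of Theorem 2(2)

Take $K$ from Lemma 4(a). The new difficulty is that $K$ may have null conormals. We thicken it by ellipsoids inscribed in a fixed causal diamond, so that changing their shape does not move their null tangent planes. A small tilt then gives strictness at those planes.

Fix a small $\delta\in(0,1)$. We will choose, in this order, $\Lambda$ large, $\epsilon$ small, $\Lambda_1$ large, $\beta$ small and $\beta'$ small. For $0\le t\le T$ put $\theta=t-s$ and $B=\epsilon e^{\Lambda t}$. Define
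$$\Phi_0=\frac{\theta^2}{\delta^2-B}+\frac{\rho^2}{B},\qquad k=\chi(\theta)e^{\Lambda_1t}+\chi(-\theta)e^{-\Lambda_1t},$$
$$\Phi=\Phi_0-\beta k+\beta'\big(\psi(x)+\psi(y)\big).$$
Here $\chi$ is smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[\delta/4,\infty)$.

We claim that (P1) and (P2) hold on the compact set $\{1/2\le\Phi_0\le2,\ p\in K\}$, which contains $\{\Phi=1,\ p\in K\}$.

Convexity near $F$ gives $\partial_\nu\rho^2\ge0$ in either variable. So (P1) holds for every $\beta'>0$. By openness, it suffices to prove (P2) with $\beta'=0$. Put
$$\sigma=\frac{\theta}{\delta^2-B},\qquad\xi=\frac ZB,\qquad\mu=|\xi|^2-\sigma^2,$$
so that $\Phi_0=\delta^2\sigma^2+B\mu$ and $\partial_B\Phi_0=-\mu$. By openness again, it suffices to treat two cases.

- **Case A:** $|\mu|\ge1$ and $\beta=0$.
- **Case B:** $|\mu|\le1$ and $\beta>0$ is small. Here $|\sigma|\ge1/(2\delta)$ and $|\theta|>\delta/4$. So locally $k=e^{\pm\Lambda_1t}$, and its derivative $k'$ has the sign of $\sigma$.

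Let $\ell=(1,e)$ satisfy $d_p\Phi(\ell)=0$. In both cases this means $\xi\cdot e=-\sigma$. Hence $\mu\ge0$ and
$$\xi=-\sigma e+\sqrt\mu\,e^\perp$$
for some unit vector $e^\perp$ orthogonal to $e$. It follows that $|\sigma|\le2/\delta$ and $\mu\le2/B$. Thus $\sigma B'$ and $\sqrt\mu\,B'$ are uniformly $o(1)$ as $\epsilon\to0$.

*The covector $d_q\Phi$ is spacelike.* We have
$$\tfrac12d_q\Phi=\big(\sigma-\tfrac12\mu B'-\tfrac12\beta k'\big)dt+\xi,$$
and
$$|\xi|^2-\big(\sigma-\tfrac12\mu B'\big)^2=\mu\big(1+\sigma B'-\tfrac14\mu B'^2\big)\ge\mu/2 .$$
This settles Case A. In Case B, the term with $\beta$ strictly decreases the modulus of the time component, so $d_q\Phi$ is again spacelike.

*Choice of $\ell'$.* Put $a=(1+\sigma B')^{-1}$, $e'=a(\cos\varphi\,e+\sin\varphi\,e^\perp)$ and $\ell'=(a,e')$. The equation $d_q\Phi(\ell')=0$ reads
$$h(\varphi):=\sigma(1-\cos\varphi)+\sqrt\mu\,\sin\varphi=\tfrac12\mu B'+\tfrac12\beta k'. \tag{8}$$
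Uniformly for $0\le r\le1$, we have $h(r\sqrt\mu B')=r\mu B'(1+o(1))$. So for $\beta=0$ there is a solution $\varphi_0=(\frac12+o(1))\sqrt\mu\,B'$.

In Case B, use the identity
$$h(\varphi_0+\vartheta)-h(\varphi_0)=h'(\varphi_0)\sin\vartheta+h''(\varphi_0)(1-\cos\vartheta),$$
in which $h''(\varphi_0)=\sigma(1+o(1))$. Choose the sign of $\vartheta$ so that $\sigma h'(\varphi_0)\sin\vartheta\ge0$. The intermediate value theorem then gives a solution $\varphi=\varphi_0+\vartheta$ of (8) with $\vartheta^2\le C\beta|k'|$. In Case A put $\vartheta=0$.

*The second derivative.* Along $(\ell',\ell)$, we have $\dot\theta=a-1$ and $\dot B=aB'$. Using (7) and completing squares,
$$\ddot\Phi\le\frac{2|e'-e-\dot B\xi|^2}{B}+\frac{2(\dot\theta+\dot B\sigma)^2}{\delta^2-B}-a^2\mu B''-a^2\beta k''+CB\big(|\xi\wedge e|^2+|\xi\wedge e'|^2\big).$$
The second term vanishes by the choice of $a$. For the first term,
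$$e'-e-\dot B\xi=a\big[(\cos\varphi-1)e+(\sin\varphi-\sqrt\mu B')e^\perp\big].$$
This vector has length at most $a\big[(\frac12+o(1))\sqrt\mu B'+|\vartheta|\big]$. Its squared length is therefore at most $a^2(\frac13\mu B'^2+C\vartheta^2)$. For the last term,
$$|\xi\wedge e|=\sqrt\mu,\qquad|\xi\wedge e'|\le a(\sqrt\mu+|\sigma\varphi|)\le a(2\sqrt\mu+|\sigma\vartheta|).$$
Altogether,
$$a^{-2}\ddot\Phi\le-\big(\tfrac13\Lambda^2-C_0\big)B\mu-\big(\Lambda_1^2-C_1\Lambda_1\big)\beta k .$$
Here $C_0$ depends only on the curvature, and $C_1$ is independent of $\Lambda_1$ and $\beta$. For $\Lambda^2>3C_0$ and $\Lambda_1>C_1$, the right side is negative in both cases. This proves the claim.

Now put $I=[3\delta,T-3\delta]$ and
$$O=\{q:\ 0<t<T,\ \Phi(q,p)<1\text{ for some }p\in K\}.$$
This open set contains $K\cap\{t=T/2\}$. On $\{\Phi\le1\}$ we have $|\theta|\le2\delta$ and $\rho\le2\delta$. In particular $t\in I$ forces $0<s<T$, where $K$ is concave. By compactness of $K$ and Lemma 6, $O$ is self-supporting over $I$.

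Proposition 5 gives a nonzero solution on $I\times M$ supported within distance $5\delta$ of $K$. Extend $V$ smoothly to $Q$, and extend $u$ by solving the Dirichlet problem. The extension is smooth, because the compatibility conditions hold at the ends of $I$. By finite speed of propagation it is supported within distance $C\delta$ of $K$. For small $\delta$, this lies in $U$. ∎

## 5. Self-supporting sets carry waves

We prove Proposition 5. As in [2, 9], we superpose waves of increasing frequency. Random coefficients will control the zeros of the sum.

### Step 1: tubes

A **tube** is a family of segments $\gamma_z:[t_-,t_+]\to\mathbb R\times M$ close to a given one, together with times $t_-<t_-'<t_+'<t_+$. The parameter $z$ is the initial position and direction, and runs over the ball $|z|\le1$ in a chart of the unit tangent bundle. We define

- the **core**, the open set $\{\gamma_z(t):|z|<1,\ t_-'<t<t_+'\}$;
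- the **caps**, the compact set $\{\gamma_z(t):|z|\le1,\ t\notin(t_-',t_+')\}$, which we require to miss $\Sigma$.

Since reflections are transversal, moving a point or direction of $\gamma_z$ by $\epsilon\ll1-|z|$ gives a ray $\gamma_{z'}$ with $|z'-z|\le C\epsilon$.

For every $q\in\operatorname{hull}_N(O)$, there is a finite family of tubes in $N$ such that $q$ lies in one of the cores, and all the caps lie in the union of $O$ and the cores. This follows by induction on $j$, where $q\in O_j$. For $j=0$, take a small tube inside $O\cap N$. For the inductive step, take the families given for the two ends of a segment through $q$, and add a sufficiently thin tube around that segment with short caps.

Apply this at the points of $\overline O\cap(I\times M)$, with $N\subset U$ of diameter at most $1$. By compactness on bounded time intervals, we get a locally finite family of tubes in $U$ whose cores cover $\overline O\cap(I\times M)$. From now on, intersect all sets with $I\times M$. Let $\mathcal O$ be the union of the cores. Then **all the caps lie in $\mathcal O\setminus\Sigma$.**

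Let $S_m$ be the set of core points $\gamma_z(t)$ with $|z|<1-1/m$ and distance greater than $1/m$ from $\Sigma$. These open sets increase to $\mathcal O\setminus\Sigma$, and $\overline{S_m}\subset\mathcal O\setminus\Sigma$.

### Step 2: beams

The **Cauchy jet** of a function $b$ at $q$ is the vector consisting of $\partial_x^\alpha b(q)$ for $|\alpha|\le n+3$ and $\partial_t\partial_x^\alpha b(q)$ for $|\alpha|\le n+2$. Let $D$ be its length. Changes of spatial coordinates act on it linearly and affect only constants below.

**Lemma 7.** For each tube and all large $m$, there is a family $\mathcal F_m$ of at most $m^C$ smooth real functions on $[t_-,t_+]\times M$ with the following properties.

(i) Each $b\in\mathcal F_m$ vanishes on $\Sigma$ and is supported in $\{\gamma_z(t):|z|<1-1/(2m)\}$. Moreover $\Box b$ vanishes to infinite order on $\Sigma$.

(ii) For every $l$, uniformly in $b$, we have $\|b\|_{C^l}\le m^{C_l}$ and $\|\Box b\|_{C^l}=O(m^{-\infty})$.

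(iii) Let $q=\gamma_z(t)$ be a core point with $|z|<1-1/m$ and $d(q,\Sigma)>1/m$. Then there are $D$ members of $\mathcal F_m$ that satisfy $\Box b=0$ near $q$ and whose Cauchy jets at $q$ have determinant at least $m^{-C}$ in modulus.

*Proof.* We use Gaussian beams with transversal reflection [18] in the following form. Let $\gamma$ be a ray of the tube, let $\lambda$ be large, and put $r=\lambda^{-1/3}$. Let $q_0\in\gamma$ have distance at least $r$ from $\Sigma$. Let $\zeta$ be a multiple of the covector $\dot\gamma^\flat$ at $q_0$, by a factor in $[1/2,2]$. Then there is a complex solution $w$ of $\Box w=0$, $w|_\Sigma=0$ on $[t_-,t_+]\times M$ such that

- $\|w\|_{C^l}\le C_l\lambda^l$;
- all derivatives of $w$ are $O(\lambda^{-\infty})$ at distance at least $r$ from $\gamma$;
- $\partial^\alpha w(q_0)=(i\lambda\zeta)^\alpha+O(\lambda^{|\alpha|-1})$ for all space-time multi-indices $\alpha$.

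To obtain $w$, sum the beam expansion to infinite order, normalize its leading amplitude at $q_0$, and remove the $O(\lambda^{-\infty})$ errors by solving a Dirichlet problem. The bounds are uniform, since the rays form a compact family.

*Localization.* Let $\chi$ equal $1$ within distance $r$ of $\gamma$ and vanish beyond distance $2r$. Then $e=\Box(\chi w)$ is $O(\lambda^{-\infty})$ in $C^\infty$.

Since $\Sigma$ is noncharacteristic, the equation $\Box c=e$ has a formal solution $\sum_{j\ge2}c_jx_n^j$ in boundary normal coordinates. Each $c_j$ is the trace of a differential operator applied to $e$. Take a cutoff $\chi_0$ supported in $[-1,1]$ and equal to $1$ near $0$, and put
$$c=\chi_0(x_n/r)\sum_j\chi_0(x_n/\delta_j)\,c_jx_n^j .$$
The quantity $\lambda^j\|c_j\|_{C^j}$ is bounded over all beams. So we can choose $\delta_j$, independently of the beam, to make the $j$-th summand at most $2^{-j}\lambda^{-j}$ in $C^{j-1}$. Then $c=O(\lambda^{-\infty})$ in $C^\infty$.

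The function $\chi w-c$ vanishes on $\Sigma$ and is supported within distance $Cr$ of $\gamma$. Its image under $\Box$ is $O(\lambda^{-\infty})$ and vanishes to infinite order on $\Sigma$.

*Independent jets.* Fix $q_0$ as in (iii), and use normal coordinates in which its ray has direction $e_1$. For $n\ge2$, the function $|\xi|$ is not rational. So the $D$ functions
$$\xi^\alpha\quad(|\alpha|\le n+3),\qquad|\xi|\,\xi^\alpha\quad(|\alpha|\le n+2)$$
are linearly independent near $e_1$. The determinant of their values at $\xi_1,\dots,\xi_D$ is thus a nonzero analytic function near $(e_1,\dots,e_1)$.

Let $\kappa$ be its order of vanishing there. Choose fixed vectors $\eta_1,\dots,\eta_D$ at which its leading Taylor term is nonzero. At $\xi_i=e_1+m^{-2}\eta_i$, the determinant has modulus at least $cm^{-2\kappa}$.

Take $\lambda=m^{2\kappa+6}$, and take the localized beams through $q_0$ with $\zeta_i=(-|\xi_i|,\xi_i)$. They are supported within distance $Cm^{-2}$ of the original ray, so they satisfy (i) and (ii). They are exact solutions within distance $r$ of $q_0$. Their Cauchy jets at $q_0$ have determinant at least $m^{-C}$ in modulus, because the relative errors $O(1/\lambda)$ are much smaller than $m^{-2\kappa}$.

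By multilinearity, a bound of this form survives when each beam is replaced by a suitable one of its real and imaginary parts. By (ii), it persists for $q$ within distance $m^{-C'}$ of $q_0$. Letting $q_0$ run over a net of that mesh completes the proof. ∎

### Step 3: the sum

For each tube choose $\chi_{\rm tube}\in C_c^\infty(t_-,t_+)$, equal to $1$ on $[t_-',t_+']$. Set
$$v=\sum_{\rm tubes}\chi_{\rm tube}(t)\sum_ma_m\sum_{b\in\mathcal F_m}\omega_b\,b,\qquad|\omega_b|\le1,$$
where $a_m\in(0,1/m]$ is a rapidly decreasing sequence chosen below.

All estimates are now on a compact time interval $J\subset I$, which meets finitely many tubes. Constants may depend on $J$, and countably many intervals $J$ suffice.

By (ii), $v$ is smooth, with $C^l$ bounds independent of the $\omega_b$. It vanishes on $\Sigma$ and is supported in the union of the tubes, which is a closed subset of $U$. All its derivatives vanish outside $\mathcal O$.

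There are rapidly decreasing sequences $(r_{l,m})_m$, **independent of the $a_m$ and $\omega_b$**, such that for large $m$
$$|\partial^\alpha\Box v(q)|\le r_{l,m}\qquad(|\alpha|\le l,\ q\notin S_{m-1}). \tag{9}$$
To see this, note that for large $m$ the caps lie in $S_{m-1}$. So near $q$, each term $\chi_{\rm tube}b$ equals $b$ or $0$. If $d(q,\Sigma)\le1/(m-1)$, then (9) follows from (i), (ii) and Taylor's formula at $\Sigma$. Otherwise, by (i), only the families $\mathcal F_{m'}$ with $2m'>m-1$ contribute at $q$, and (9) follows from (ii).

Now take $a_m=m^{-N_m}$, where $1\le N_m\to\infty$ so slowly that
$$r_{l,m}=O(a_m^N)\qquad\text{for all }l,\ N\text{ and }J. \tag{10}$$
A diagonal argument provides such a sequence.

### Step 4: nondegeneracy

Let $L$ be the vector field $\nabla v$, so that $Lh=\langle\nabla v,\nabla h\rangle$. Take the $\omega_b$ independent and uniform in $[-1,1]$. We claim that almost surely, for all large $m$,
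$$\mathcal D:=\sum_{j=0}^{n+3}(L^jv)^2\ge a_m^C\qquad\text{on }S_m\cap\{t\in J\}. \tag{11}$$

Fix $q\in S_m$, and condition on all coefficients except those of the $D$ functions in (iii). Near $q$ we then have $v=v_*+w$, where $v_*$ is fixed and $\Box w=0$. The Cauchy jet of $w$ at $q$ lies in the unit ball of $\mathbb R^D$ and has probability density at most $a_m^{-C}$. Write it as $(y_0,\dots,y_{n+3})$, where $y_j$ collects the derivatives of order $j$.

The pair $(v,dv)(q)$ is a translate of $(y_0,y_1)\in\mathbb R^{n+2}$. Hence
$$\mathbb P\big(|v(q)|+|dv(q)|\le3\epsilon\big)\le a_m^{-C}\epsilon^{n+2}. \tag{12}$$

For $j\ge2$, induction gives
$$L^jv=2\,\nabla^jv(\nabla v,\dots,\nabla v)+\text{terms involving derivatives of }v\text{ of order}<j .$$
The equation $\Box w=0$ determines the full $j$-jet of $w$ linearly from $y_0,\dots,y_j$. So when $y_0,\dots,y_{j-1}$ are fixed, $L^jv(q)$ is an affine function of $y_j$.

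Its linear part is $2\,j!\,H(\nabla v(q))$. Here $H$ is the homogeneous polynomial of degree $j$ that has Cauchy jet $y_j$ and is annihilated by the principal part of $\Box$ frozen at $q$. Among these polynomials are the powers $\zeta^j$ of null covectors $\zeta$, and null covectors span the cotangent space. So the linear part has norm at least $c|dv(q)|^j$.

Integrating successively in $y_{n+3},\dots,y_2$, we obtain
$$\mathbb P\Big(|dv(q)|\ge\epsilon,\ \max_{2\le j\le n+3}|L^jv(q)|\le2\eta\Big)\le a_m^{-C}\epsilon^{-C}\eta^{n+2}. \tag{13}$$

Apply (12) on a net in $S_m\cap\{t\in J\}$ of mesh $c\epsilon$, and (13) on a net of mesh $c\eta$. These nets have $O(\epsilon^{-n-1})$ and $O(\eta^{-n-1})$ points. Choose $\epsilon$, and then $\eta\le\epsilon/2$, to be large fixed powers of $a_m$. The probability that any of these events occurs is then $O(a_m^2)=O(m^{-2})$. By Borel–Cantelli, almost surely none occurs for large $m$.

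Now use the deterministic $C^l$ bounds on $v$, with $c$ small. The first net gives $|v|+|dv|\ge2\epsilon$ throughout $S_m\cap\{t\in J\}$. At each point of the second net, either $|v|\ge\epsilon$ or $|dv|\ge\epsilon$, and in both cases $\max_{0\le j\le n+3}|L^jv|\ge2\eta$. So this maximum is at least $\eta$ throughout, which proves (11).

Fix coefficients for which (11) holds for all our intervals $J$. Then $\mathcal D>0$ on $\mathcal O\setminus\Sigma$. In particular $v\not\equiv0$.

### Step 5: the real potential

We cannot simply divide $\Box v$ by $v$, because $v$ has zeros. Instead we multiply $v$ by a positive function. The identity used for this is an instance of Gromov's algebraic solution of underdetermined equations [8, §2.3.8]. A correction with a sum-of-squares denominator also appears in [14].

On $\mathcal O\setminus\Sigma$, put
$$f_j=-\frac{\Box v\;L^jv}{2\mathcal D},\qquad0\le j\le n+3 .$$
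By (9), (10) and (11), every derivative of $f_j$ tends to zero on $S_m\setminus S_{m-1}$ as $m\to\infty$, uniformly for $t\in J$. Since $\overline{S_m}\subset\mathcal O\setminus\Sigma$, all derivatives of $f_j$ tend to zero at the boundary of $\mathcal O\setminus\Sigma$. Thus $f_j$ extends by zero to a smooth function on $I\times M$, and
$$-\tfrac12\Box v=\sum_jf_jL^jv$$
holds everywhere. Define
$$h=\sum_j\sum_{i=0}^{j-1}(-1)^i(L^if_j)(L^{j-1-i}v),\qquad h_0=\sum_j(-1)^jL^jf_j .$$
The sum in $Lh$ telescopes, giving $Lh+h_0v=\sum_jf_jL^jv=-\frac12\Box v$. Therefore $u=e^hv$ satisfies
$$\Box u=e^h\big(\Box v+2Lh+(\Box h+\langle\nabla h,\nabla h\rangle)v\big)=\big(\Box h+\langle\nabla h,\nabla h\rangle-2h_0\big)u .$$
So $\Box u+Vu=0$, with the smooth real potential $V=2h_0-\Box h-\langle\nabla h,\nabla h\rangle$. The function $u$ has the same zeros as $v$. This proves Proposition 5 and completes the proofs of Theorems 1 and 2. ∎

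## 6. Proof of Corollary 3

(a) Put the circumcentre at the origin. If $T>2R$, then $|x|^2-(1-\epsilon)(t-T/2)^2+\epsilon$ is a Carleman weight for $[0,T]\times E$ when $\epsilon$ is small.

Conversely, suppose that $T\le2R$ and that $\phi$ is a weight for $[0,T]\times E$. The origin is a convex combination of points $Re_i\in E$ with $|e_i|=1$. Let $t_0$ maximize $\phi(\cdot,0)$. Then $\phi(t_0,0)>0$ and $\phi_t(t_0,0)=0$. Also $d_x\phi(t_0,0)(e_i)\ge0$ for some $i$.

Follow the light ray $r\mapsto(t_0\pm r,re_i)$ to the nearer of the times $0$ and $T$. It stays in $[0,T]\times E$, since $r\le T/2\le R$. Along it $\phi$ is convex with nonnegative initial slope, so $\phi$ is positive at its end. This contradicts the definition of a weight.

If $T<2R$, apply this to a slightly smaller homothetic copy of $E$ inside its interior. Theorem 2(2) then gives a nonzero wave supported in $[0,T]\times E$.

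(b) If $\Gamma$ contains a closed hemisphere, then $f=|x-x_0|^2$ verifies (C) on the complement of a given neighbourhood of $\Gamma$, for $x_0$ far enough in the opposite direction.

Otherwise $\partial M\setminus\Gamma$ meets every open hemisphere. So the origin is a convex combination of finitely many points $v_i\in\partial M\setminus\Gamma$. Let $E$ be the union of the radii $[0,v_i]$. If $f$ verified (C) on $E$, convexity along each radius and $\partial_\nu f(v_i)<0$ would give $df_0(v_i)<0$ for every $i$, which is impossible. Since $E$ is disjoint from $\Gamma$, Theorem 1(2) gives a nonzero wave vanishing near $\Gamma$ for all time.

(c) Let $E$ be the complement of slightly larger open domains of the same kind. Suppose that $f$ verifies (C) on $E$, and consider a maximum point of $f|_E$. It is not on $\partial M$, since $\partial_\nu f<0$ there. Every other point of $E$ is the midpoint of a short geodesic in $E$, along which $f$ is strictly convex. This is a contradiction, so Theorem 1(2) applies. ∎
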